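# The fibres of the commutator map in groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a finite simple group of Lie type over $\mathbb F_q$. We show that every nontrivial element of $S$ is a commutator in $(1+O(q^{-1/2}))|S|$ ways, with an implied constant independent of the type, rank and characteristic. The only exceptions are the transvections in $\mathrm{PSL}_n(q)$, $n\ge3$, and in $\mathrm{PSU}_n(q)$, $n$ odd, for which we find the main term. This settles Shalev's uniformity conjecture for groups of Lie type. We deduce that the commutator morphism of every simply connected simple algebraic group is flat off the centre, and we determine the number of irreducible components of every noncentral fibre.

## 1. Introduction

For a finite group $H$, write $\rho_\chi(g)=\chi(g)/\chi(1)$. Frobenius' formula reads
$$\omega_H(g):=\frac{\#\{(x,y)\in H^2:[x,y]=g\}}{|H|}=\sum_{\chi\in \mathrm{Irr}(H)}\rho_\chi(g).$$

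Gurevich and Howe [GH1] developed their theory of rank in order to attack Shalev's uniformity conjecture [Sh]. In their formulation, it says that $\omega_S(g)\to1$ as $q\to\infty$, for every $g\ne1$ in a simple group $S$ of Lie type over $\mathbb F_q$. Their conjectures on rank have since been proved [Pa, Kr]. On the motivating problem, the best results I know are the following.

- The conjecture holds for almost all elements (Garion–Shalev [GS]) and for $\mathrm{SL}_2$ [GH2]. For elements of large support in classical groups, it follows quickly from the character bound of Larsen–Tiep [LT].
- Larsen and Lu [LL] proved that the commutator morphism of $\mathrm{SL}_n$ is flat off the centre. Their count is an upper bound, with a constant depending on $n$.
- Lu [Lu] obtained the asymptotic count in $\mathrm{GL}_n(q)$ at regular semisimple elements, and guessed that it holds at all noncentral ones. See also [HLV] for generic classes of $\mathrm{GL}_n$.
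- The conjecture fails for transvections in $\mathrm{PSL}_3(q)$ and $\mathrm{PSU}_3(q)$. This can be read from the character tables, and I claim no novelty for it.

We treat all elements of all groups of Lie type, uniformly in the rank. For $g$ in a classical group, $\mathrm{supp}(g)$ denotes the least codimension of an eigenspace of a lift of $g$ on the natural module, over $\overline{\mathbb F}_q$.

**Theorem A.** *There are absolute constants $C,c>0$ with the following property. Let $S$ be a finite simple group of Lie type over $\mathbb F_q$, and let $1\neq g\in S$.*

*(a) Unless $g$ is a transvection in $\mathrm{PSL}_n(q)$ or $\mathrm{PSU}_n(q)$ with $n\ge3$,*
$$|\omega_S(g)-1|\le Cq^{-1/2}.$$
*If $S$ is classical, the left side is also at most $Cq^{-c\,\mathrm{supp}(g)}$.*

*(b) For these transvections, with absolute implied constants,*
$$\omega_S(g)=\begin{cases}\Big(1+\dfrac{n-2}{\gcd(n,q-1)}\Big)\big(1+O(1/q)\big),&S=\mathrm{PSL}_n(q),\\[2mm] 1-\dfrac1{\gcd(n,q+1)}+O(1/q),&S=\mathrm{PSU}_n(q),\ n\text{ odd},\\[2mm] 1+O(1/q),&S=\mathrm{PSU}_n(q),\ n\text{ even}.\end{cases}$$

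Letting only the rank grow does not give uniformity; see Remark 6.2.

**Theorem B.** *Let $\mathbf G$ be a simply connected simple algebraic group over an algebraically closed field of any characteristic. The commutator morphism $\mathbf G^2\to\mathbf G$ is flat over the complement of the centre. Every noncentral fibre is irreducible of dimension $\dim\mathbf G$, except that the fibre over a transvection in $\mathrm{SL}_n$ has exactly $n-1$ components, all of that dimension.*

The number $n-1$ also occurs for pairs of matrices whose additive commutator has rank at most one [Ne].

The proof has three parts. In bounded rank (§3) we prove a character ratio bound, valid in all characteristics, which beats the number of characters except at a short list of elements. In large rank (§§4–5) we follow the idea of Gluck and of Gurevich–Howe of restricting to unipotent radicals. It bounds the character ratio at an element of support at least two by the relative dimension of a Jacquet module. Elements of support one require cancellation, which we obtain from Euler products (§6).

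## 2. Tools

The constants $C,c>0$ and all implied constants are absolute unless they carry a subscript, and they may change from line to line. Finitely many groups can always be ignored. Bold letters denote algebraic groups with a Frobenius map $F$, and plain letters their groups of fixed points. We write $r$ for the semisimple rank, and $\epsilon_{\mathbf G}$ for $-1$ to the power of the $\mathbb F_q$-rank. A class function is *uniform* if it is a linear combination of Deligne–Lusztig characters $R_{\mathbf T}^\theta$.

We use the following published results.

**(F1)** If $H$ is quasisimple of Lie type over $\mathbb F_q$, $g$ is noncentral and $\chi\ne1$, then $|\rho_\chi(g)|\le Cq^{-1/2}$ [Gl].

**(F2)** If $H=\mathrm{SL}_n,\mathrm{SU}_n,\mathrm{Sp}_n$ or $\Omega_n$ over $\mathbb F_q$ is quasisimple, then $|\rho_\chi(g)|\le\chi(1)^{-c\,\mathrm{supp}(g)/n}$ [LT]. Also $\chi(1)\ge q^{cn}$ for $\chi\neq1$ [LaS], and $|\mathrm{Irr}(H)|\le Cq^r$ [FG].

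**(F3)** *Jordan decomposition* [L1, L2; DM1, 13.23–13.25]. For connected reductive $\mathbf G$, the characters $\chi\in\mathrm{Irr}(G)$ correspond to classes of pairs $(s,\psi)$. Here $s\in G^*$ is semisimple and $\psi$ is a unipotent character of $C_{G^*}(s)$. Put $\mathbf H=C^\circ_{\mathbf G^*}(s)$. If $(\mathbf T,\theta)$ is dual to $(\mathbf T^*,s)$, then
$$\langle\chi,R_{\mathbf T}^\theta\rangle=\epsilon_{\mathbf G}\epsilon_{\mathbf H}\langle\psi|_H,R_{\mathbf T^*}^{\mathbf H}1\rangle,\qquad \chi(1)=|G^*:C_{G^*}(s)|_{p'}\,\psi(1).$$
If $C_{\mathbf G^*}(s)$ lies in an $F$-stable Levi subgroup $\mathbf L^*$, then $\pm\chi$ is Lusztig induced from an irreducible character of $L$.

**(F4)** The characteristic function of a semisimple class of $G$ is uniform. So is that of $\mathcal O^F$, for any $F$-stable class $\mathcal O$ of $\mathbf G$ [GM, Chapter 2, especially Theorem 2.7.11].

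**(F5)** For $q\ge q_0(r)$, the two-variable Green function $Q_{\mathbf L}^{\mathbf G}(u,v)$ vanishes unless $v\in\overline{u^{\mathbf G}}$ ([DM2], based on [DLM, Lemma 6.9]). This rests on Lusztig's comparison theorem [L3, 1.14]. The restriction on $p$ in [L3] served only to ensure cleanness of cuspidal character sheaves, which is known for all $p$ [L4].

**Restriction.** Suppose $G'\lhd G$ has abelian quotient and restriction to $G'$ is multiplicity free. This holds for all the pairs used below [L2]. Let $\kappa(\chi)$ be the number of constituents of $\chi|_{G'}$. It equals the order of the stabilizer of $\chi$ in $\mathrm{Irr}(G/G')$. Summing over $G$-orbits on $\mathrm{Irr}(G')$ gives
$$\omega_{G'}(g)=\frac1{|G:G'|}\sum_{\chi\in\mathrm{Irr}(G)}\kappa(\chi)^2\rho_\chi(g)\qquad(g\in G').\tag{2.1}$$
The characters of $G/G'$ contribute exactly $1$.

**A signed average over tori.** In (F3), let $\psi^\circ$ be a constituent of $\psi|_H$. Give each $F$-stable maximal torus $\mathbf T^*\le\mathbf H$ a weight proportional to $\epsilon_{\mathbf T^*}\langle\psi^\circ,R^{\mathbf H}_{\mathbf T^*}1\rangle$, with total weight $1$. Write $E_\chi$ for the resulting signed average. For every uniform function $f$,
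$$\frac{\langle\chi,f\rangle}{\chi(1)}=E_\chi\left[\frac{\langle R_{\mathbf T}^\theta,f\rangle}{R_{\mathbf T}^\theta(1)}\right].\tag{2.2}$$
Indeed, by the orthogonality relations the uniform projection of $\chi$ is
$$|C_{G^*}(s)|^{-1}\sum_{\mathbf T^*}|T|\,\langle\chi,R_{\mathbf T}^\theta\rangle R_{\mathbf T}^\theta.$$
Moreover $|T|R^\theta_{\mathbf T}(1)=\epsilon_{\mathbf G}\epsilon_{\mathbf T}|G|_{p'}$, and the normalization follows by taking $f$ to be the regular character. If $\mathbf H$ is a direct product, then $E_\chi$ is the product of the averages for the factors.

## 3. Bounded rank

In this section $\mathbf G$ is simple of adjoint type. We regard $B_2$ as $C_2$, and in characteristic $2$ we replace $B_r$ by $C_r$.

**Proposition 3.1.** *Let $q\ge q_0(r)$. Suppose $\chi=\pm R_{\mathbf L}^{\mathbf G}\xi$, with $\chi$ and $\xi$ irreducible. If $g\in G$ and $\mathcal O=g^{\mathbf G}$, then*
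$$|\rho_\chi(g)|\le C_r\,q^{-\frac12\left(\dim\mathcal O-\dim(\overline{\mathcal O}\cap\mathbf L)\right)}.$$
*The right side is read as $0$ if the intersection is empty.*

*Proof.* For proper $\mathbf L$, the Mackey formula [BM] expresses $\|R_{\mathbf L}^{\mathbf G}f\|^2$ as a sum of $O_r(1)$ inner products of Lusztig restrictions of $f$ and its conjugates. By induction on the semisimple rank, $R_{\mathbf L}^{\mathbf G}$ and its adjoint ${}^*R_{\mathbf L}^{\mathbf G}$ have operator norm $O_r(1)$.

Let $f$ be the characteristic function of $g^G$, so $\|f\|=|C_G(g)|^{-1/2}$. Let $tv\in L$ be a Jordan decomposition. By the character formula, $({}^*R_{\mathbf L}^{\mathbf G}f)(tv)$ is a linear combination of terms
$$Q_{C^\circ_{\mathbf L}(t)}^{C^\circ_{\mathbf G}(t)}(u,v^{-1})\,f(tu).$$
By (F5), it vanishes unless $tv\in\overline{\mathcal O}$. Cauchy–Schwarz now gives
$$|\chi(g)|=|C_G(g)|\,|\langle\xi,{}^*R_{\mathbf L}^{\mathbf G}f\rangle|\le C_r\,|C_G(g)|^{1/2}\,\xi(1)\left(\frac{|\overline{\mathcal O}\cap L|}{|L|}\right)^{1/2}.$$
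Since $\chi(1)=|G:L|_{p'}\xi(1)\ge c_r|G:L|^{1/2}\xi(1)$, we get
$$|\rho_\chi(g)|\le C_r\big(|\overline{\mathcal O}\cap L|/|g^G|\big)^{1/2}.$$
Finally, $\overline{\mathcal O}\cap\mathbf L$ is a union of $O_r(1)$ classes of $\mathbf L$. So it has $O_r(q^{\dim(\overline{\mathcal O}\cap\mathbf L)})$ rational points, while $|g^G|\ge c_rq^{\dim\mathcal O}$. ∎

Call $g\in\mathbf G$ **small** in either of two cases:

- $\mathbf G$ has type $A$, $B$ or $C$, and $\mathrm{supp}(g)=1$. (Type $D$ has no elements of support one.)
- $\mathbf G$ has type $C_2$, and $g$ is conjugate to $\mathrm{diag}(x,{}^tx^{-1})$ for a nonscalar involution $x\in\mathrm{GL}_2$.

In the second case, $g$ has support one in $\mathrm{SO}_5$ if $p$ is odd. If $p=2$, it is the image of a transvection under the graph automorphism.

**Lemma 3.2.** *Let $\mathcal O$ be a nontrivial class which is not small. Let $\mathbf L$ be a Levi subgroup with $d=\dim Z(\mathbf L)\ge1$. Then $\dim\mathcal O-\dim(\overline{\mathcal O}\cap\mathbf L)>2d$.*

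*Proof.* Suppose that $v\in\overline{\mathcal O}\cap\mathbf L$ satisfies $\dim\mathcal O-\dim v^{\mathbf L}\le2d$. If $v=1$, then $\mathcal O$ is a unipotent class of dimension at most $2r$. All such nontrivial classes are small [LiS]. So $v\ne1$.

Take $\mathbf L$ standard. We build a chain $\mathbf L=\mathbf L_0<\dots<\mathbf L_d=\mathbf G$ by adjoining one simple root at a time. If $v$ is central in $\mathbf L_i$, adjoin a simple root $\alpha$ with $\alpha(v)\neq1$. Otherwise, adjoin a root adjacent to a simple factor that $v$ does not centralize. In both cases $v$ does not centralize the new simple factor of $\mathbf L_{i+1}$.

Let $\mathbf U_i^\pm$ be the unipotent radicals of the two parabolic subgroups of $\mathbf L_{i+1}$ with Levi factor $\mathbf L_i$. In a simple group, the Levi factor of a proper parabolic acts faithfully, modulo the centre of the group, on the unipotent radical. So $v$ centralizes neither $\mathbf U_i^+$ nor $\mathbf U_i^-$. The open cell $\mathbf U_i^-\mathbf L_i\mathbf U_i^+$ gives
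$$\dim v^{\mathbf L_{i+1}}-\dim v^{\mathbf L_i}=\operatorname{codim}C_{\mathbf U_i^+}(v)+\operatorname{codim}C_{\mathbf U_i^-}(v)\ge2 .$$
Hence $v\in\mathcal O$, and equality holds at every step. In particular, $C_{\mathbf U}(v)$ has codimension one in $\mathbf U=\mathbf U^+_{d-1}$.

Now $\mathbf U$ is an open cell in $\mathbf G/\mathbf P$ for a maximal parabolic $\mathbf P$. In exceptional types, the fixed locus of a nontrivial element on $\mathbf G/\mathbf P$ has codimension at least two [LLS, Theorem 1]. So $\mathbf G$ is classical. We use two facts from linear algebra.

(i) If $\dim X,\dim Y\ge2$ and $x\otimes y-1$ has rank at most one on $X\otimes Y$, then $x$ and $y$ are scalar and $x\otimes y=1$. Indeed, triangularizing $y$ shows that the rank is at least $\mathrm{supp}(x)\dim Y$, and symmetrically.

(ii) If $x\in \mathrm{GL}(X)$ is nonscalar and $\dim X=a$, then $x-1$ has rank at least $a-1$ on $S^2X$, and at least $a-2$ on $\Lambda^2X$. To see this, choose $e$ with $e,xe$ independent. The kernel of $e'\mapsto(x-1)(e\cdot e')$ lies in $\langle xe\rangle$ in the first case, and in $\langle e,xe\rangle$ in the second.

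In type $A$ we have $\mathbf U=\mathrm{Hom}(Y,X)$. By (i), one of $X,Y$ is a line, and so $\mathrm{supp}(v)=1$.

In the other types, write the natural module as $X\oplus V_0\oplus X^*$ and $v=(x,y)$, with $a=\dim X$. Then $\mathbf U$ has layers $X\otimes V_0$ and $Z$. Here $Z=\Lambda^2X$ in the orthogonal case, and $Z=(S^2X^*)^*$ in the symplectic case. The ranks of $v-1$ on the two layers add up to at most one.

- *Case $a=1$.* Suppose $x\ne\pm1$. In the symplectic case, $v$ is then nontrivial on both layers. In the orthogonal case, the $x^{-1}$-eigenspace of $y$ is totally singular of codimension at most one, although $\dim V_0\ge5$. So $x=\pm1$, and $\mathrm{supp}(v)=1$.
- *Case $a\ge2$, $\dim V_0\ge2$.* By (i), $v$ is central.
- *Case $a=r\ge2$, $\dim V_0\le1$.* If $x$ is scalar, then $v$ is trivial on both layers and is central. Let $x$ be nonscalar. By (ii), types $D_r$ ($r\ge4$) and $C_r$ ($r\ge3$) are impossible. In type $B_r$ ($r\ge3$), $v$ is nontrivial on both layers. In type $C_2$, the Jordan form of $x$ shows that rank one on $Z$ forces $x^2=1$.

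So $v$ is trivial or small, a contradiction. ∎

**Proposition 3.3.** *If $S$ has rank $r$ and $1\ne g\in S$ is not small, then $\omega_S(g)=1+O_r(q^{-1/2})$.*

*Proof.* First exclude the Suzuki and Ree groups. By (2.1), it suffices to bound $\sum|\rho_\chi(g)|$ over the nonlinear characters of the adjoint group $G$.

Centralizers of semisimple elements of $\mathbf G^*$ are connected. Given $\chi\leftrightarrow(s,\psi)$, let $\mathbf L^*$ be the centralizer of $Z^\circ(\mathbf H)$, and put $d=\dim Z(\mathbf H)=\dim Z(\mathbf L^*)$. There are $O_r(1)$ classes of subgroups $\mathbf H$, and $s\in Z(\mathbf H)^F$. So there are $O_r(q^d)$ characters with a given $d$.

For $d=0$ use (F1). For $d\geq1$, (F3), Proposition 3.1 and Lemma 3.2 give $|\rho_\chi(g)|\le C_rq^{-d-1/2}$.

For the remaining groups, in which we count no element as small, the known class lists and character degrees give:

| $S$ | number of characters | order of $C_S(g)$ | all but $O(1)$ degrees |
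|---|---|---|---|
| ${}^2B_2(q)$ | $O(q)$ | $O(q^2)$ | $\ge cq^2$ |
| ${}^2G_2(q)$ | $O(q)$ | $O(q^3)$ | $\ge cq^3$ |
| ${}^2F_4(q)$ | $O(q^2)$ | $O(q^{15})$ | $\ge cq^{10}$ |

Apply (F1) to the $O(1)$ exceptional characters. For the rest, use Cauchy–Schwarz and $\sum_\chi|\chi(g)|^2=|C_S(g)|$. ∎

## 4. Counting characters of classical groups

Let $G$ be $\mathrm{GL}_n^\varepsilon(q)$, $\mathrm{Sp}_n(q)$ or $\mathrm{SO}^{(\pm)}_n(q)$. Here $\varepsilon=\pm1$ and $\mathrm{GL}^-=\mathrm{GU}$. For even $q$, $\mathrm{SO}_n$ means the connected group, with $n$ even, and we identify the dual of $\mathrm{Sp}_n$ with $\mathrm{Sp}_n$. Let $G'=\mathrm{SL}^\varepsilon_n$, $\mathrm{Sp}_n$ or $\Omega_n$ accordingly. Put $\nu=n$ in type $A$, and $\nu=r$ otherwise.

The eigenvalues $\alpha$ of a semisimple $s\in G^*$ define an effective divisor $f=\sum m_\Gamma\Gamma$ of degree $\nu$ on a curve over $\mathbb F_q$. In type $A$, the curve is $\mathbb G_m$ with Frobenius $\alpha\mapsto\alpha^{\varepsilon q}$. Otherwise it is the affine line with coordinate $t=\alpha+\alpha^{-1}$.

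We have $H=\prod H_\Gamma$ and $\psi^\circ=\bigotimes\psi_\Gamma$, with $H_\Gamma=\mathrm{GL}^\pm_{m_\Gamma}(q^{\deg\Gamma})$. The exception is at $t=\pm2$, where $H_\Gamma$ is symplectic or special orthogonal of rank $m_\Gamma$. Each $H_\Gamma$ has at most $\exp(C\sqrt{m_\Gamma})$ unipotent characters. So $O(w(f))$ characters have divisor $f$, where
$$w(f)=\prod_{m_\Gamma\ge2}\exp(C\sqrt{m_\Gamma}).$$
Put $D(f)=\sum_{m_\Gamma\ge1}(m_\Gamma-1)\deg\Gamma$.

**Lemma 4.1.** *For any fixed constant in the definition of $w$, we have $\sum_{\deg f=k}w(f)q^{D(f)/4}=O(q^k)$.*

*Proof.* There are at most $2q^j$ effective divisors of degree $j$. Separate off the points of multiplicity one. The sum is then at most
$$2q^k\prod_\Gamma\Big(1+\sum_{m\ge2}\exp(C\sqrt m)\,q^{((m-1)/4-m)\deg\Gamma}\Big)\le 2q^k\exp\Big(C\sum_{j\ge1}q^{j}q^{-7j/4}\Big).\qquad∎$$

Let $N$ and $N_H$ be the numbers of positive roots of $\mathbf G$ and $\mathbf H$. The order formulas give $|G|_{p'}\ge cq^{N+\nu}$ and $|H|_{p'}\le(3/2)^\nu q^{N_H+\nu}$. Also $\kappa(\chi)\le n$. Hence each constituent $\varphi$ of $\chi|_{G'}$ satisfies
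$$\varphi(1)\ge c\,n^{-1}q^{N-N_H-0.6\nu}\,\psi^\circ(1).\tag{4.1}$$

**Lemma 4.2.** *Let $j\ge1$.*

*(a) At most $\exp(C\sqrt j)$ unipotent characters of $G$ have degree at most $q^{jn}$.*

*(b) At most $q^{Cj}$ irreducible characters of $G'$ have degree at most $q^{jn}$.*

*(c) If $\mathbf G$ has irreducible root system and $u\ne1$ is unipotent, then $\sum|\rho_\psi(u)|=O(q^{-1/2})$, the sum being over the unipotent characters $\psi\neq1$.*

*Proof.* The usual centralizer formulas give
$$\dim x^{\mathbf G}\ge n(\mathrm{supp}(x)-1)/2\tag{4.2}$$
for semisimple $x$, and for unipotent $x$ in the complex group of the same type.

(a) By [L1, Chapters 4 and 13], the families of unipotent characters are indexed by distinct unipotent classes $\mathcal O$ of the complex group, with two properties.

- A family has at most $4^b$ members, where $b$ is the number of distinct Jordan block sizes of $\mathcal O$.
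- Each member's degree is a polynomial in $q$ of degree $\frac12\dim\mathcal O$. It has the form $2^{-i}q^a\prod\Phi_d(q)$, with $i\le n$ and with at most $n$ factors $\Phi_1$.

Since $\Phi_d(q)\ge q^{(\deg\Phi_d)/2}$ for $d\ge2$, the inequality $\psi(1)\le q^{jn}$ implies $\dim\mathcal O\le Cjn$. By (4.2), $\mathcal O$ has support at most $Cj$. Removing the first column of its Jordan type leaves a partition of size at most $Cj$. So there are at most $\exp(C\sqrt j)$ such classes, and each has $b\le C\sqrt j$.

(b) By (4.1) and (4.2), $\mathrm{supp}(s)\le C_1j$ for an absolute $C_1$. If $C_1j\ge n/4$, use $|\mathrm{Irr}(G')|\le Cq^r$. Otherwise some rational point $\Gamma$ has $m_\Gamma\ge\nu-C_1j$, and $\kappa(\chi)\le2$. By (4.1) and (a), there are at most $\exp(C\sqrt j)$ choices for $\psi_\Gamma$. By Lemma 4.1, there are at most $q^{Cj}$ choices for the other data.

(c) Unipotent characters restrict irreducibly to $G'$. By (a), (F1) and (F2), the sum is at most
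$$\sum_{j\ge1}\exp(C\sqrt j)\min\big(Cq^{-1/2},q^{-c(j-1)}\big)=O(q^{-1/2}).\qquad∎$$

## 5. Large rank and support at least two

Let $V$ be the natural module. Let $P=LU$ be the stabilizer of a plane in the linear case, and of a singular line otherwise. For a character $\chi$ afforded by a module $M$, put
$$J(\chi)=J_P(\chi)=\frac{\dim M^U}{\dim M}=\frac1{|U|}\sum_{u\in U}\rho_\chi(u).$$

**Proposition 5.1.** *For large $r$, $\ \sum_{1\ne\varphi\in\mathrm{Irr}(G')}J(\varphi)=O(q^{-1/2})$.*

*Proof.* The character $\mathrm{Ind}_U^G1$ is Harish-Chandra induced from the regular character of $L$, so it is uniform. By the Mackey formula for tori,
$$\frac{\langle R_{\mathbf T}^\theta,\mathrm{Ind}_U^G1\rangle}{R_{\mathbf T}^\theta(1)}=\frac{\#\{G\text{-conjugates of }\mathbf P\text{ containing }\mathbf T\}}{|G:P|}.$$
The numerator counts fixed points on $W/W_P$, so it is the same in the dual group. Apply (2.2), first in $G$ and then in $H$. This gives
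$$J_P(\chi)=\frac1{|G:P|}\sum_{P^*\ni s}J_{P^*\cap H}(\psi^\circ).\tag{5.1}$$
Here $P^*$ runs over the stabilizers of the $s$-invariant planes, or singular lines, in the natural module of $G^*$.

By (2.1), we must bound $|G:G'|^{-1}\sum\kappa(\chi)^2J(\chi)$ over nonlinear $\chi$. We divide the terms of (5.1) into two kinds.

*First kind.* The plane or line lies in an $\alpha$-eigenspace, where $\alpha^{q-\varepsilon}=1$ in type $A$ and $\alpha=\pm1$ otherwise. There are at most $2|G:G'|$ such $\alpha$. Let $\Gamma$ be the corresponding point, and write $m_\Gamma=\nu-j$.

The term in (5.1) depends only on $\psi_\Gamma$. Its sum over $\psi_\Gamma\ne1$ is $O(1)$ if $m_\Gamma$ is bounded. For larger $m_\Gamma$, the relevant unipotent radical has order at least $q^{m_\Gamma-1}$, and Lemma 4.2(c) bounds that sum by
$$O(q^{-1/2})+\exp(C\sqrt{m_\Gamma})\,q^{1-m_\Gamma}=O(q^{-1/2}).$$

The planes or lines in the eigenspace form a proportion $O(q^{-2j})$ of all of them. By Lemma 4.1, the data away from $\Gamma$ can be chosen in $O(q^j)$ ways. Also $\kappa(\chi)\le j+2$: in type $A$ the stabilizer of $\chi$ permutes the eigenvalues freely, so $\kappa(\chi)\le n/m_\Gamma$. The terms with $j\ge1$ therefore contribute
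$$O\Big(\sum_{j\ge1}j^2q^{-j}\Big)=O(1/q).$$

For $j=0$, the characters with $\psi_\Gamma\neq1$ contribute $O(q^{-1/2})$. If $j=0$ and $\psi_\Gamma=1$, then $\chi$ is linear, unless $G^*=\mathrm{SO}_{2r+1}$ and $\alpha=-1$. That case gives $O(1)$ characters, each with a proportion $O(1/q)$ of lines.

*Second kind.* Any other invariant plane or line involves at most two points $\Gamma$, whose degrees add up to at most two. Suppose these points account for degree $k$ in $f$. There are $O(q^2n^2)$ choices for the points and their multiplicities, and at most $\exp(C\sqrt n)$ for their unipotent characters. There are $O(q^k)$ planes or lines, and $O(q^{\nu-k})$ choices for the other data. Since $|G:P|\ge cq^{2r-2}$ and $\kappa\le n$, the total is at most $\exp(C\sqrt r)\,q^{5-r}$. This is $O(1/q)$ for large $r$. ∎

**Proposition 5.2.** *Let $g\in G'$ have support $\ell\ge2$, and let $r$ be large in terms of $\ell$. For every $\varphi\in\mathrm{Irr}(G')$,*
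$$|\rho_\varphi(g)|\le J(\varphi)+q^{-r+C_\ell}.$$

*Proof.* Let $M$ afford $\varphi$. Let $h$ be the scalar multiple of $g$ with $\mathrm{rank}(h-1)=\ell$. It is rational and preserves the form, if there is one. Conjugation by $g$ and by $h$ agree.

*Linear groups.* Choose $X\le V$ with $\dim X\le2\ell$ and $(h-1)X=(h-1)V\le X$. Choose a plane $Y\le(h-1)V$.

The element $g$ acts on the abelian unipotent group $\mathrm{Hom}(V/X,X)$ by composition with $h$. Only the weight spaces of $g$-fixed characters of this group contribute to $\varphi(g)$. Those characters are trivial on $A=\mathrm{Hom}(V/X,Y)$. Hence $|\varphi(g)|\le\dim M^A$.

Now $A\le U=\mathrm{Hom}(V/Y,Y)$. A nontrivial character of $U$ corresponds to a nonzero map $Y\to V/Y$. It is trivial on $A$ only if the image lies in $X/Y$. For a random conjugate of $X$ under the stabilizer of $Y$, this has probability at most $q^{2\ell-n}$. Averaging over these conjugates proves the claim.

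*The other groups.* Let $\mathbb K=\mathbb F_q$ or $\mathbb F_{q^2}$ be the field of $V$. Take the form linear in the first variable, with $\langle v,w\rangle=\tau\overline{\langle w,v\rangle}$ and $\tau=\pm1$.

The space $(h-1)V$ lies in a nondegenerate subspace of dimension at most $2\ell$. So we can write $V=(X\oplus X')\perp V_0$, with $X,X'$ totally singular and fixed pointwise by $h$, and with $\dim V_0\le2\ell+2$.

Let $\mathcal N$ be the unipotent radical of the stabilizer of $X$. Let $Z\le\mathcal N$ be the central subgroup acting trivially on $X^\perp$. Then $\mathcal N/Z=\mathrm{Hom}(V_0,X)$, and $g$ centralizes $Z$. For $x,y\in X$, define $z(x,y)\in Z$ by
$$z(x,y):w\mapsto w+\langle w,y\rangle x-\tau\langle w,x\rangle y .$$
The map $z$ is biadditive, and $z(ax,y)=z(x,\bar ay)$. A direct calculation shows that lifts to $\mathcal N$ of $\langle\cdot,v\rangle x$ and $\langle\cdot,v'\rangle y$ have commutator $z(x,-\langle v,v'\rangle y)$.

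Put $A_x=z(x,X)$. Let $\pi$ be an irreducible representation of $\mathcal N$ on which $Z$ acts by $\lambda$, and let $R_\pi$ be the $\mathbb K$-subspace $\{x\in X:\lambda(A_x)=1\}$. The pairing $\lambda([\cdot,\cdot])$ on $\mathcal N/Z$ has radical $\mathrm{Hom}(V_0,R_\pi)$. So the operators $\pi(u)$, for $u$ running over representatives of $\mathrm{Hom}(V_0,X/R_\pi)$, form a basis of $\mathrm{End}(\pi)$.

Suppose $\pi$ is $g$-stable, with unitary intertwiner $I$. Conjugation by $I$ permutes this basis up to scalars of modulus one. The fixed points form a subgroup of index $|X:R_\pi|^\ell$. Taking the trace of this conjugation gives
$$|\operatorname{tr}I|^2\le(\dim\pi)^2\,|X:R_\pi|^{-\ell}.$$
On the isotypic component $M_\pi$, the element $g$ acts as $I$ tensored with a unitary operator. Components that are not $g$-stable contribute nothing to the trace. Since $\ell\ge2$,
$$|\varphi(g)|\le\sum_\pi\frac{\dim M_\pi}{|X:R_\pi|}=\frac1{|X|}\sum_{x\in X}\dim M^{A_x}.\tag{5.2}$$

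The term $x=0$ contributes at most $q^{-r+C_\ell}\dim M$. For $x\ne0$, let $U$ be the unipotent radical of the stabilizer of $\mathbb Kx$. The commutator formula gives $[U,U]\le A_x\le U$.

The group $\bar U=U/[U,U]$ is the space $x^\perp/\mathbb Kx$. The one exception is the symplectic group in characteristic two, where $\bar U$ is the quadratic space of dimension $2r-1$, with one-dimensional radical, lying over $x^\perp/\mathbb Kx$. In all cases $|\bar U|\ge q^{2r-2}$, and the image of $A_x$ is a totally singular subspace with at least $q^{r-C_\ell}$ elements.

Let $\mu$ be a nontrivial character of $\bar U$. The stabilizer of $\mathbb Kx$ is transitive on the singular lines of $\bar U$. So the probability that $\mu$ is trivial on a random conjugate of $A_x$ is at most
$$q^{-r+C_\ell}+\big|\text{mean of }\mu\text{ on the nonzero singular vectors}\big|.$$
The singular vectors are either all of $\bar U$, or the zeros of an $\mathbb F_q$-quadratic form whose polar form has radical of dimension at most one. By quadratic Gauss sums, there are at least $|\bar U|/2q$ of them, and the sum of $\mu$ over them has modulus at most $(q|\bar U|)^{1/2}$. The mean is therefore $O(q^{3-r})$. Thus
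$$\dim M^{A_x}\le\dim M^U+q^{-r+C_\ell}\dim M,$$
and (5.2) finishes the proof. ∎

**Proposition 5.3.** *There is an absolute $r_0$ such that, for $r\ge r_0$ and $g\in G'$ of support $\ell\geq2$,*
$$\sum_{1\ne\varphi\in\mathrm{Irr}(G')}|\rho_\varphi(g)|\le C\min(q^{-1/2},q^{-c\ell}).$$

*Proof.* Group the characters by $q^{(j-1)n}<\varphi(1)\le q^{jn}$. By (F2) and Lemma 4.2(b), the sum is at most $\sum_{j\ge1}q^{Cj-c\ell j}$. This proves the claim for $\ell$ above an absolute constant $\ell_0$.

Now let $2\le\ell\le\ell_0$, so that $C_\ell$ is absolute. By Witt's lemma, the subspace $(h-1)V$ has at least $q^{2\ell r-C}$ conjugates. In the linear case the same holds for the pair consisting of the image and kernel of $h-1$. Hence $|C_{G'}(g)|\le q^{2N-3r+C}$.

By Cauchy–Schwarz, the characters of degree at least $q^{N-0.8r}$ contribute at most
$$\big(|\mathrm{Irr}(G')|\,|C_{G'}(g)|\big)^{1/2}q^{0.8r-N}\le q^{-0.2r+C}.$$

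For any other character, (4.1) gives $N_H\ge r/10$ when $r$ is large. Since $N_H\le C(D(f)+1)^2$, we get $D(f)\ge c\sqrt r$. By Lemma 4.1 there are at most $Cnq^{\nu-c\sqrt r}$ such characters. By Propositions 5.1 and 5.2, the nontrivial ones contribute at most
$$O(q^{-1/2})+Cn\,q^{C-c\sqrt r}.$$
For large $r$, both contributions are $O(q^{-1/2})$. ∎

## 6. Support one

For a power series put $\|\sum a_kz^k\|=\sum|a_k|q^{-k}$. This norm is submultiplicative. Call a series $\Phi$ **tame** if $\|\Phi-1\|=O(1/q)$. Let $\mathcal P(z)=\prod_{i\ge1}(1-z^i)^{-1}$.

### Linear and unitary groups

**Proposition 6.1.** *Let $n\ge2$, and let $g\in G'=\mathrm{SL}^\varepsilon_n(q)$ have support one. If $g$ is not a transvection, then $\omega_{G'}(g)=1+O(1/q)$. If $g$ is a transvection, then*
$$\omega_{\mathrm{SL}_n(q)}(g)=(n-1)(1+O(1/q)),\qquad \omega_{\mathrm{SU}_n(q)}(g)=\tfrac12(1+(-1)^n)+O(1/q).$$

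*Proof.* Put $Q=\varepsilon q$ and $[n]=(Q^n-1)/(Q-1)$. Let $\Lambda$ be the group of $(q-\varepsilon)$-th roots of unity. It is both the centre of $G$ and the set of rational points of our curve. Duality gives a perfect pairing $(\cdot,\cdot)$ on $\Lambda$, with $\rho_\chi(\zeta)=(\det s,\zeta)$.

Using $\mathrm{SL}_2\cong\mathrm{SU}_2$ when $n=2$, we may write $g=\zeta h$ with $\zeta\in\Lambda$. Here $h$ is either $\mathrm{diag}(a,1,\dots,1)$ with $1\ne a\in\Lambda$, or a transvection, in which case we put $a=1$. In both cases $a\zeta^n=1$. Let $e$ be the order of $\zeta$. Then $e=1$ exactly when $g$ is a transvection.

*Step 1: character ratios.* Let $\mathbf T$ have type $w\in S_n$. For $a\neq1$, the character formula gives
$$\frac{R_{\mathbf T}^\theta(h)}{R_{\mathbf T}^\theta(1)}=\frac1{[n]}\sum_{i:\,w(i)=i}\theta_i(a).$$
For a transvection, Morris' formula for Green polynomials (see [LL, §3]) and Ennola duality give
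$$\frac{R_{\mathbf T}^\theta(h)}{R_{\mathbf T}^\theta(1)}=\frac{Q^{n-1}\mathrm{fix}(w)/[n]-1}{Q^{n-1}-1}.$$

Let $\lambda_\Gamma$ be the partition labelling $\psi_\Gamma$. Fixed points of $w$ come only from rational points $\alpha\in\Lambda$. At such a point, with $\lambda=\lambda_\alpha$, the weight of a cycle type in $E_\chi$ is proportional to the corresponding term in the power-sum expansion of the Schur function $s_\lambda$, specialized at $p_k=(1-Q^k)^{-1}$. So the average number of fixed points is
$$\frac{p_1\,\partial s_\lambda/\partial p_1}{s_\lambda}=\frac1{1-Q}\sum_{\mu=\lambda-\square}\frac{s_\mu}{s_\lambda}=B(\lambda):=\sum_{(i,j)\in\lambda}Q^{j-i}.$$

The last identity is known; here is a proof. Let $\lambda$ have $k$ parts, and put $x_i=Q^{\lambda_i+k-i}$. The hook formula and Lagrange interpolation give
$$\sum_\mu \frac{s_\mu}{s_\lambda}=\sum_i(1-x_i)\prod_{j\ne i}\frac{x_i/Q-x_j}{x_i-x_j}=\sum_iQ^{1-i}(1-Q^{\lambda_i})=(1-Q)B(\lambda).$$

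Put $\beta_\chi=[n]^{-1}\sum_{\alpha\in\Lambda}(\alpha,a)B(\lambda_\alpha)$. By (2.2),
$$\rho_\chi(h)=\beta_\chi\quad(a\ne1),\qquad \rho_\chi(h)=\frac{Q^{n-1}\beta_\chi-1}{Q^{n-1}-1}\quad(a=1).\tag{6.1}$$

*Step 2: summing over $\mathrm{Irr}(G)$.* Define
$$K(z)=\prod_{i\ge1}\frac{1-\varepsilon z^i}{1-qz^i},\qquad\Theta(z)=\prod_{i\ge1}\frac{(1-z^i)^2}{(1-Qz^i)(1-z^i/Q)},\qquad b(z)=\frac{Q(\Theta(z)-1)}{(Q-1)^2}.$$
The one-point formula of Bloch and Okounkov [BO, §6] states that $\sum_\lambda B(\lambda)z^{|\lambda|}=\mathcal P(z)b(z)$. The same identity is used in [HLV] for generic classes.

For $k\geq1$, exactly $q^{k-1}$ effective divisors of degree $k$ have a given determinant. Hence
$$\prod_\Gamma\mathcal P\big((\det\Gamma,\zeta)z^{\deg\Gamma}\big)=K(z^e),$$
and $\sum_\chi\rho_\chi(\zeta)$ is the coefficient of $z^n$ in this series. Inserting the weight $B(\lambda_\alpha)$ multiplies the product by $b((\alpha,\zeta)z)$. Since $(\alpha,\zeta)^e=1$ and $a\zeta^n=1$, every $\alpha$ then makes the same contribution, and
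$$\frac1{q-\varepsilon}\sum_\chi\rho_\chi(\zeta)\beta_\chi=\frac{[z^n]\,b(z)K(z^e)}{[n]}=\frac{Q}{Q-1}\cdot\frac{Q^n}{Q^n-1}\,(W_e-k_e),\tag{6.2}$$
where
$$W_e=Q^{-n}[z^n]\,\Theta(z)K(z^e),\qquad k_e=Q^{-n}[z^n]\,K(z^e).$$

The series $(1-Qz)\Theta(z)$ and $(1-qz)K(z)$ are tame, and so is $K(z^e)$ for $e\ge2$. Therefore:

- for $e\ge2$, we have $W_e=1+O(1/q)$ and $k_e=O(1/q)$;
- $k_1=\varepsilon^n+O(1/q)$;
- $W_1=(n+1)(1+O(1/q))$ if $\varepsilon=1$, and $W_1=\frac12(1+(-1)^n)+O(1/q)$ if $\varepsilon=-1$.

By (6.1) and (6.2), $(q-\varepsilon)^{-1}\sum_\chi\rho_\chi(g)$ equals $(1+O(1/q))(W_e-k_e)$ when $a\ne1$. When $a=1$ there is an extra term $-(1+O(1/q))\varepsilon k_e$. These are the asserted values.

*Step 3: passing to $G'$.* By (2.1), it remains to bound the contribution of the characters with $\kappa=\kappa(\chi)\ge2$.

Their data are invariant under the subgroup of $\Lambda$ of order $\kappa$, so they descend along $\alpha\mapsto\alpha^\kappa$ to data of degree $n/\kappa$. By Lemma 4.1, $O(q^{n/\kappa-m})$ of them have a prescribed $\lambda_\alpha$ of size $m$. Also $|B(\lambda_\alpha)|\le mq^{m-1}$, and (6.1) gives
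$$|\rho_\chi(g)|\le Cq^{1-n}\Big(1+\sum_\alpha|B(\lambda_\alpha)|\Big).$$
So their total contribution to (2.1) is at most $\exp(C\sqrt n)\,q^{-n/2}=O(1/q)$. ∎

**Remark 6.2.** Fix $q>2$ and $\zeta\in\mathbb F_q^\times$ of order $e\ge2$. Let $n\to\infty$ with $\gcd(n,q-1)=1$, and put $g=\zeta\,\mathrm{diag}(\zeta^{-n},1,\dots,1)$. Taking the residue at $z=1/q$ in (6.2) gives $\omega_{\mathrm{PSL}_n(q)}(g)\to K(q^{-e})>1$. So $|S|\to\infty$ does not imply uniformity, even away from transvections.

### Symplectic and orthogonal groups

**Proposition 6.3.** *Let $r\ge2$, and let $S=\mathrm{PSp}_{2r}(q)$, or $S=\Omega_{2r+1}(q)$ with $q$ odd. If $g\in S$ has support one, then $\omega_S(g)=1+O(q^{-1/2})$.*

*Proof.* Here $g$ is a transvection in the first case, and the negative of a reflection in the second. Let $G=\mathrm{Sp}_{2r}(q)$ or $\mathrm{SO}_{2r+1}(q)$.

A maximal torus $T$ is a product of cyclic groups of orders $q^{k_i}-\eta_i$, with $\eta_i=\pm1$. Put $\eta(T)=\prod\eta_i$. For odd $q$, let $\iota\in T$ have all coordinates $-1$, and put $\delta=(-1)^{(q-1)/2}$. We write $x\approx y$ for $x=y(1+O(q^{-1/2}))$.

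*Step 1: the Green function at a transvection.* A transvection $u\in\mathrm{Sp}_{2r}$ with centre $\langle v\rangle$ fixes an isotropic flag exactly when $v$ lies in its Lagrangian. So the Springer fibre of $u$ is a full flag bundle over the Lagrangian Grassmannian of $v^\perp/\langle v\rangle$.

Its cohomology has dimension $2^{r-1}r!$ and is generated by the Chern roots $x_i$ of the Lagrangian. They satisfy $x_1\cdots x_r=0$, because $v$ is a nowhere vanishing section. The cohomology is therefore the coinvariant algebra of type $D_r$, as an equivariant quotient of that of type $C_r$.

Green functions are graded traces on this cohomology, for all $p$ and $q$ [GM, §2.8]. Comparing the invariants of the two Weyl groups gives
$$\frac{R^\theta_{\mathbf T}(u)}{R^\theta_{\mathbf T}(1)}=\frac{q^r\eta(T)-1}{q^{2r}-1}.\tag{6.3}$$

By (F4) and (2.2), a unipotent character $\psi$ of $\mathrm{Sp}_{2m}(q)$ therefore satisfies
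$$E_\psi[\eta]=q^{-m}\big(1+(q^{2m}-1)\rho_\psi(u)\big),$$
where $\rho_\psi(u)$ is averaged over all transvections. With Lemma 4.2(c), this gives
$$|E_\psi[\eta]|\le q^m,\qquad a_m:=\sum_\psi E_\psi[\eta]\approx q^m.\tag{6.4}$$
The same numbers arise for $\mathrm{SO}_{2m+1}(q)$, since the multiplicities $\langle\psi,R_{\mathbf T}^1\rangle$ agree in types $B$ and $C$ [L1]. Put $\mathcal A(z)=\sum_{m\geq0} a_mz^m$, with $a_0=1$.

*Step 2: Euler products.* We claim that
$$\sum_\chi E_\chi[\eta]\approx q^r\ \ (G=\mathrm{Sp}),\qquad\sum_\chi E_\chi[\eta\,\theta(\iota)]\approx q^r\ \ (q\text{ odd}),\qquad\sum_\chi E_\chi[\theta(\iota)]\approx\delta^rq^r\ \ (G=\mathrm{SO}).\tag{6.5}$$

If $s$ has coordinates $s_i$ in the cyclic factors of $T^*$, then $\theta(\iota)=\prod_i s_i^{(q^{k_i}-\eta_i)/2}$. Write $T^*=\prod T_\Gamma$. Both $\eta(T)$ and $\theta(\iota)$ are products of the following local terms, where $m=m_\Gamma$.

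| point $\Gamma$ | factor of $\eta(T)$ | factor of $\theta(\iota)$ |
|---|---|---|
| $t=2$ | $\eta(T_\Gamma)$ | $1$ |
| $t=-2$, $q$ odd | $\eta(T_\Gamma)$ | $\delta^m\eta(T_\Gamma)$ |
| any other | $\eta_\Gamma^m$ | $\sigma_\Gamma^m$ |

Here $\eta_\Gamma=1$ if $\alpha\in\mathbb F_q(t)$, and $\eta_\Gamma=-1$ otherwise. Also $\sigma_\Gamma=\alpha^{(q^{\deg\Gamma}-\eta_\Gamma)/2}$. For odd $q$, $\eta_\Gamma$ is the quadratic character of $t^2-4$ in the residue field, and $\sigma_\Gamma$ is that of $t+2=(\alpha^{1/2}+\alpha^{-1/2})^2$.

By (F3), each sum in (6.5) is the coefficient of $z^r$ in a product over $\Gamma$. The points $t\neq\pm2$ contribute
$$\prod_{i\ge1}\prod_\Gamma\big(1-\gamma_\Gamma^{\,i}z^{i\deg\Gamma}\big)^{-1},\qquad\gamma\in\{\eta,\ \eta\sigma,\ \sigma\}.$$
The part with $i\ge2$ is tame, by taking absolute values. For odd $q$, the part with $i=1$ is the $L$-function, at $\pm z$, of a nontrivial quadratic Dirichlet character modulo $t^2-4$. It therefore equals $1\pm z$. For even $q$, it is the quotient of the zeta functions of $\mathbb G_m\setminus\{1\}$ and $\mathbb A^1\setminus\{0\}$, which is $1-z$. So this whole contribution is tame.

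Now consider $t=\pm2$. If $G=\mathrm{Sp}$ and $q$ is odd, the factor of $C_{G^*}(s)$ at $t=-2$ is $\mathrm O^\pm_{2m}(q)$. Both types occur, and $\eta(T_\Gamma)$ equals the type. So in the first two sums, the local term at $t=-2$ is a sign independent of the torus. That point contributes a series with coefficients at most $\exp(C\sqrt m)$, which is tame, while $t=2$ contributes $\mathcal A(z)$. In the third sum, $t=2$ contributes a tame series and $t=-2$ contributes $\mathcal A(\delta z)$. Now (6.4) gives (6.5).

*Step 3: symplectic groups.* All transvections are conjugate under $\mathrm{Aut}(S)$, so we may average $\omega_S$ over them. For odd $q$, the characters of $S$ are selected by the factor $\frac12(1+\theta(\iota))$; for even $q$, $S=G$. By (2.2), (6.3) and (6.5),
$$\omega_S(u)=\frac{q^{2r}(1+O(q^{-1/2}))-|\mathrm{Irr}(S)|}{q^{2r}-1}\approx1.$$

*Step 4: orthogonal groups.* Let $\eta_0$ be the type of the $(-1)$-eigenspace of $g$. Since $g\in\Omega_{2r+1}(q)$, we have $\eta_0=\delta^r$.

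The only negative reflection in $T$ is $\iota$, and it is conjugate to $g$ exactly when $\eta(T)=\eta_0$. The centralizer of $g$ is $\mathrm O_{2r}^{\eta_0}(q)$. The character formula gives
$$\frac{R^\theta_{\mathbf T}(g)}{R^\theta_{\mathbf T}(1)}=\frac{(\eta_0+\eta(T))\,\theta(\iota)}{q^r+\eta_0}.$$
By (2.2) and (6.5), $\sum_\chi\rho_\chi(g)\approx2$.

In view of (2.1), it remains to bound the contribution of the characters with $\kappa(\chi)=2$. Their divisors are invariant under $t\mapsto-t$. Let $m$ be the common multiplicity at $t=\pm2$. Applying Lemma 4.1 in the variable $t^2$ shows that there are at most $\exp(C\sqrt r)\,q^{(r-2m)/2}$ such characters. By (6.4), each has $|\rho_\chi(g)|\le Cq^{m-r}$. Their total contribution is at most $\exp(C\sqrt r)\,q^{-r/2}=O(q^{-1/2})$. ∎

## 7. Proofs of the theorems

If $S=G'/Z$ with $Z$ central, then Frobenius' formula gives
$$\omega_S(gZ)=\frac1{|Z|}\sum_{z\in Z}\omega_{G'}(zg).\tag{7.1}$$

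**Proof of Theorem A.** For elements of support one in type $A$, combine Proposition 6.1 with (7.1). At most one of the elements $zg$ is a transvection. This gives (b), and gives (a) for the other such elements.

The remaining small elements are covered by Proposition 6.3. In type $C_2$ we also use $\mathrm{PSp}_4(q)\cong\Omega_5(q)$ for odd $q$, and the graph automorphism for even $q$.

For all other elements, use Proposition 5.3 if $S$ is classical of rank at least $r_0$, and Proposition 3.3 otherwise. When the support is bounded, the second estimate in (a) follows from the first. ∎

**Proof of Theorem B.** Let $X_g$ be the fibre over $g$. It is nonempty [Re], and each of its components has dimension at least $\dim\mathbf G$.

First work over $\overline{\mathbb F}_p$, with $\mathbf G$ split and $g$ noncentral. Let $Z$ be the finite group of central points. Let $q\to\infty$ through fields over which $g$, the points of $Z$ and all components of all the $X_{zg}$ are defined. By Lang–Weil,
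$$\omega_{\mathbf G(\mathbb F_q)}(zg)\sim c_{zg}\,q^{\dim X_{zg}-\dim\mathbf G},$$
where $c_{zg}\ge1$ is the number of components of top dimension.

If $\mathbf G=\mathrm{SL}_n$ and $g$ has support one, Proposition 6.1 gives the asserted dimension and number of components. Otherwise, Theorem A and (7.1) show that the average of these quantities over $z\in Z$ tends to $1$. This forces $\dim X_{zg}=\dim\mathbf G$ and $c_{zg}=1$ for every $z$.

For a general field, consider the Chevalley group scheme over $\mathbb Z$. The noncentral points at which the geometric fibre has the wrong dimension or the wrong number of components form a constructible set [EGA IV, §§9.2, 9.7]. If this set were nonempty, it would contain a point with finite residue field, which we have just excluded.

Finally, a morphism of smooth varieties whose fibres all have the expected dimension is flat. ∎
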